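\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Var}{\operatorname{Var}}

\title[The marriage market with pair-specific shocks]{Unique equilibria and scale effects in a marriage market with transfers and pair-specific shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the Choo-Siow marriage model and its separable extensions, a person's random tastes depend only on the observed type of the partner. When each couple also draws its own shock and utility is transferable, the resulting market has been studied by simulation.

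We determine the large-market limit of such non-separable models, for general type distributions and for perfect or imperfect transfers. All stable matchings agree on all but a vanishing fraction of the population. They converge to a unique equilibrium, whose substitution effects we sign. With perfect transfers, this equilibrium minimizes an explicit convex function.

For shocks with exponential tails of scale $\tau$, we solve the model: it behaves like a separable one in which the surplus $\Phi_{kl}$ is replaced by $\Phi_{kl}+\tau\log\mu_{kl}$, where $\mu_{kl}$ is the mass of marriages between types $k$ and $l$. Logit tastes give a Cobb-Douglas matching function that joins the formula of Choo and Siow to that of Dagsvik and Menzel, and whose returns to scale measure the non-separability. A balanced market that grows with its parameters fixed converges to entropic optimal transport. This yields a quantitative form of a conjecture of Chiappori, Nguyen and Salani\'e on the bias of the Choo-Siow estimator.

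JEL Classification: C62, C78, J12

KEYWORDS: marriage market, non-separable surplus, random assignment, unique equilibrium, comparative statics, entropic transport.
\end{abstract}

\maketitle

\section{Introduction}

Choo and Siow \cite{CS} turned the transferable utility marriage market into an empirical tool by adding noise to preferences. Decker, Lieb, McCann and Stephens \cite{DLMS} showed that this model has a single equilibrium, found it by convex minimization, and determined the signs of its substitution effects. These results, and their extensions to other noise distributions \cite{GS} and to imperfect transfers \cite{GKW}, rely on \emph{separability}: a man's random taste may depend on a woman's observed type, but not on her identity. Attraction between two particular people is ruled out.

To allow for it, one writes the gain from a marriage between man $i$ of observed type $k$ and woman $j$ of observed type $l$ as
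\begin{equation}\label{model}
w_{ij}=\Phi_{kl}+(\epsilon_{il}-\epsilon_{i0})+(\eta_{jk}-\eta_{j0})+\tau\xi_{ij},
\end{equation}
where $\epsilon$ and $\eta$ are the usual tastes and each pair draws an independent shock $\xi_{ij}$. Once $\tau>0$, the market is no longer cleared by finitely many prices. It becomes a random assignment problem. In their 2026 survey, Chiappori, Nguyen and Salani\'e \cite[\S3.2]{CNS} report that they know of no study of its properties, and they explore it by solving simulated linear programs. Does a large market of this kind have a deterministic marital distribution? Is that distribution unique, and can it be computed? How wrong are estimates that assume separability?

This paper answers these questions. Theorem \ref{T:main} identifies the limit of all stable matchings in a class of markets containing a centered version of \eqref{model}. The class allows arbitrary individual heterogeneity and nonlinear or bounded transfers. Theorem \ref{T:closed} solves \eqref{model} when $\xi$ has an exponential tail. For logit tastes with scales $\sigma_m,\sigma_f\ge\tau$, the answer is
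\begin{equation}\label{CD}
\mu_{kl}^{\,\sigma_m+\sigma_f-\tau}=e^{\Phi_{kl}}\,\mu_{k0}^{\sigma_m}\,\mu_{0l}^{\sigma_f},
\end{equation}
where $\mu_{kl}$ counts marriages and $\mu_{k0},\mu_{0l}$ count singles. The Choo-Siow formula is the boundary case $\tau=0$, $\sigma_m=\sigma_f$.

\subsection{Organization}
Section \ref{S:model} describes the model and ends with a discussion of related work. Section \ref{S:results} states the results, and Section \ref{S:derived} draws consequences from them. Uniqueness and comparative statics are proved in \S\ref{S:unique}, existence and convergence in \S\ref{S:cavity}, and the variational principle in \S\ref{S:variational}. Section \ref{S:exponential} treats exponential tails. An appendix collects two facts about Gumbel variables.

\subsection{Further remarks}
The best of $n$ pair-specific shocks grows with $n$, so there are two natural limits. If marriages and singles both make up a positive fraction of the population, the systematic surplus must offset this growth. We call this the \emph{centered} regime; it is the scaling used without transfers in \cite{Menzel}. If all parameters stay \emph{fixed}, as in \eqref{model}, almost everyone on the short side marries. We treat the first regime in general, and the second for perfect transfers and exponential tails.

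Random assignment problems are usually analyzed through the local limit of the graph of acceptable pairs. That limit need not be locally finite here: if tastes are Gumbel with scale at least $\tau$, the number of mutually acceptable partners of a typical person diverges even in the centered regime. We instead prove a one-sided bound on the offers each person receives. We then show that this bound must be an equality, since otherwise there would be more married men than marriages.

\section{The Non-Separable Marriage Model}\label{S:model}

\subsection{Setting}
Let $X$ and $Y$ be locally compact separable metric spaces of male and female types. They carry finite nonzero Borel measures $m$ and $f$, with total masses $|m|$ and $|f|$. A type records everything about one person, observed or not; in \eqref{model} it includes the tastes. The $n$th market $G=G_n$ has $M_n$ men and $N_n$ women, where $M_n/n\to|m|$ and $N_n/n\to|f|$. Their types $x_i$ and $y_j$ are independent, with laws $m/|m|$ and $f/|f|$.

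Each pair has a set $\F_{ij}\subset[0,\infty)^2$ of utility gains, relative to remaining single, which they can achieve by marrying. This set is compact, possibly empty, and downward closed in the quadrant. Given the types, the sets $\F_{ij}$ are independent, and the law of $\F_{ij}$ depends only on $n$ and (measurably) on $(x_i,y_j)$.

An \emph{outcome} is a matching $\M$ together with payoffs $u_i,v_j$ that vanish for singles and satisfy $(u_i,v_j)\in\F_{ij}$ for couples. It is \emph{stable} if no $\F_{ij}$ contains a point $(u,v)$ with $u>u_i$ and $v>v_j$. In that case we also call $\M$ stable. Stable outcomes always exist \cite{CK,Kaneko}: apply deferred acceptance to finite $\delta$-nets of the sets $\F_{ij}$, and pass to a convergent subsequence as $\delta\to0$.

Our hypotheses involve only the \emph{compatibility rate}
\[
\lambda_n(x,y,u,v):=n\Pr\big((u,v)\in\F_{ij}\mid x_i=x,\ y_j=y\big).
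\]
It is non-increasing in $u$ and $v$, and we set it to zero when either is infinite.
\begin{itemize}
\item[(A1)] Each $\lambda_n$ is continuous in $(u,v)$. Moreover, $\lambda_n$ converges uniformly on compact subsets of $X\times Y\times[0,\infty]^2$ to a finite continuous function $\lambda$.
\item[(A2)] Where it is positive, $\lambda$ is strictly decreasing in $u$ and in $v$.
\item[(A3)] For each $x$ and each $u<\infty$ there are $C<\infty$ and $\kappa\in L^1(f)$ such that $\lambda(x,y,0,v)\le C\lambda(x,y,u,v)+\kappa(y)$ for all $y,v$.
\end{itemize}
Hypothesis (A3) will ensure that men are not certain to marry. It holds, for instance, if $\lambda(x,\cdot,0,0)$ is integrable for each $x$.

Utility is \emph{transferable} if $\F_{ij}=\{(u,v)\in[0,\infty)^2\mid u+v\le w_{ij}\}$. The rate then has the form $\lambda=\Lambda(x,y,u+v)$, and the stable matchings are those that maximize the total surplus \cite{SS}. We write $W_n$ for this maximum. Rectangular sets $\F_{ij}$ describe a market without transfers, and other shapes describe imperfect transfers.

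Our main example has transferable utility. Let $\Phi$ be continuous on $X\times Y$ and let $\tau>0$. Let the $\xi_{ij}$ be i.i.d., independent of the types, with an atomless law satisfying $e^z\Pr(\xi>z)\to1$ as $z\to\infty$. The Gumbel, logistic and exponential laws qualify. The centered and fixed regimes are, respectively,
\begin{align}
w_{ij}&=\Phi(x_i,y_j)+\tau(\xi_{ij}-\log n),\label{centered}\\
w_{ij}&=\Phi(x_i,y_j)+\tau\xi_{ij}.\label{fixed}
\end{align}
The centered model satisfies (A1)--(A3), with no integrability condition on $\Phi$, and
\begin{equation}\label{exprate}
\lambda(x,y,u,v)=e^{(\Phi(x,y)-u-v)/\tau}.
\end{equation}
Any continuous law in the Gumbel domain of attraction, such as the normal law, gives the same rate after its own affine normalization. Other tails give other rates. For example, $w_{ij}=\Phi-n\xi_{ij}$ with $\xi$ uniform on $[0,1]$ gives $\lambda=(\Phi-u-v)_+$.

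\subsection{The limiting equilibrium}
Attach to each person a standard exponential variable, denoted $s$ for men and $t$ for women. Thus we put
\[
\tilde X=X\times(0,\infty),\quad d\tilde m=e^{-s}\,dm\,ds,\qquad
\tilde Y=Y\times(0,\infty),\quad d\tilde f=e^{-t}\,df\,dt.
\]
Given measurable functions $U$ on $\tilde X$ and $V$ on $\tilde Y$, set
\[
h^m(x,u)=\int\lambda(x,y,u,V(y,t))\,d\tilde f,\qquad
h^f(y,v)=\int\lambda(x,y,U(x,s),v)\,d\tilde m.
\]
If $V$ describes the women's reservation utilities, a man of type $x$ should receive a Poisson number of offers worth at least $u$, with mean $h^m(x,u)$. His best offer then has the law of $\min\{u\ge0\mid h^m(x,u)\le s\}$. This motivates the following definition.

\begin{definition}[Equilibrium]
An \emph{equilibrium} is a pair of measurable functions $U,V$ with values in $[0,\infty)$ such that, almost everywhere,
\begin{equation}\label{eq}
\begin{aligned}
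h^m(x,U(x,s))&\le s,&&\text{with equality if }U(x,s)>0,\\
h^f(y,V(y,t))&\le t,&&\text{with equality if }V(y,t)>0.
\end{aligned}
\end{equation}
Its \emph{marital distribution} $\mu$ is the projection to $X\times Y$ of the measure $\lambda(x,y,U,V)\,d\tilde m\,d\tilde f$.
\end{definition}

These are the market clearing conditions of a deterministic economy in which the individuals have capacities $s$ and $t$.

\smallskip\noindent
\textbf{Problem (Non-separable matching).} \emph{Does \eqref{eq} have exactly one solution? Does that solution describe the stable matchings of large finite markets, and how does it depend on the populations and on the surplus?}

\subsection{Summary of progress and related literature}
Without transfers, the corresponding theory is well developed. Dagsvik \cite{Dagsvik} derived the matching function $\mu_{kl}=\Pi_{kl}\mu_{k0}\mu_{0l}$ from extreme value preferences, and also considered menus of contracts. Menzel \cite{Menzel} proved that it is the limit of all stable matchings. Arnosti \cite{Arnosti} introduced a Poisson continuum model for general preferences and proved uniqueness through a rural hospital theorem. We claim no novelty for rectangular sets $\F_{ij}$. Our uniqueness proof belongs to the same family of counting arguments.

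With transferable utility and identically distributed weights, our equations are the cavity equations of M\'ezard and Parisi \cite{MP}. Rigorous forms of the cavity method are due to Aldous \cite{Aldous} and W\"astlund \cite{Wastlund} for the assignment problem, and to \cite{GNS,ELMP,KL} for sparse graphs with independent, identically distributed weights and finite mean degree. The recursion \eqref{cavity} below comes from this tradition. Its monotonicity is a version of the classical effect of entry in two-sided markets \cite{DG}. The convexity in Theorem \ref{T:variational} is convexity in quantile functions, which is McCann's displacement convexity \cite{McCann} on the line.

Mourifi\'e and Siow \cite{MS} introduced Cobb-Douglas matching functions, deriving them from peer effects and studying their equilibria. Here they arise with no externality. Entropic transport was obtained from a separable logit model by Dupuy and Galichon \cite{DuG}, and is used as a relaxation of Gumbel-perturbed assignment in \cite{Mena}. The decomposition of Gumbel variables in the appendix is due to Cardell \cite{Cardell}.

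To our knowledge, the following are new: the limit theorem for heterogeneous markets with transfers, its variational principles, and the solution of \eqref{model}.

\section{Precise Statement of Results}\label{S:results}

\subsection{General shocks and transfers}

\begin{theorem}[Existence, uniqueness and convergence]\label{T:main}
Assume \textup{(A1)--(A3)}. An equilibrium exists and is unique up to null sets. Its marital distribution $\mu$ leaves single a fraction $e^{-h^m(x,0)}$ of the men of type $x$, and a fraction $e^{-h^f(y,0)}$ of the women of type $y$. For every bounded continuous function $g$ on $X\times Y$,
\[
\max_{\M}\Big|\frac1n\sum_{(i,j)\in\M}g(x_i,y_j)-\int g\,d\mu\Big|\to0
\quad\text{and}\quad
\max_{\M,\M'}\frac{|\M\setminus\M'|}{n}\to0
\]
in probability, where the maxima are over all stable matchings of $G_n$.
\end{theorem}

\begin{theorem}[Comparative statics]\label{T:statics}
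Assume \textup{(A1)--(A3)}, and let $(U,V)$ be an equilibrium for $(m,f)$. Let $(U',V')$ be an equilibrium for the same $\lambda$ and for populations $m'\le m$ and $f'\ge f$ with the same null sets as $m$ and $f$. Then $U\le U'$ and $V\ge V'$ almost everywhere. In particular, adding men weakly raises the fraction of singles in every male type and weakly lowers it in every female type.
\end{theorem}

For transferable utility, put $\bar\Lambda(x,y,r)=\int_r^\infty\Lambda(x,y,z)\,dz$. Define a convex function of non-negative $U$ and $V$ by
\begin{equation}\label{energy}
\mathcal E(U,V):=\int sU\,d\tilde m+\int tV\,d\tilde f+\iint\bar\Lambda(x,y,U+V)\,d\tilde m\,d\tilde f.
\end{equation}

\begin{theorem}[Variational principle and payoffs]\label{T:variational}
Assume \textup{(A1)--(A3)} and transferable utility, and let $(U,V)$ be the equilibrium. All limits below are in probability.

\textup{(a)} Suppose there are non-negative $a\in L^1(m)$ and $b\in L^1(f)$ such that
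\begin{equation}\label{UI}
\lim_{z\to\infty}\limsup_{n\to\infty}\ n\,\E\big(w_{11}-a(x_1)-b(y_1)-z\big)_+=0.
\end{equation}
Then $(U,V)$ is the unique minimizer of $\mathcal E$, and $W_n/n\to\min\mathcal E$.

\textup{(b)} The empirical distribution of the men's types and highest stable payoffs converges weakly to the law of $(x,U(x,s))$ under $\tilde m/|m|$. The analogous statement holds for women.

\textup{(c)} For $z\ge0$, consider the couples for which the husband's stable payoffs fill an interval of length at least $z$. Their number, divided by $n$, converges to $\iint\Lambda(x,y,U+V+z)\,d\tilde m\,d\tilde f$.
\end{theorem}

\subsection{Exponential tails}
Let $\mathcal R$ be the set of densities $\varrho\ge0$ with respect to $m\otimes f$ whose marginal densities $\varrho_X=\int\varrho\,df$ and $\varrho_Y=\int\varrho\,dm$ are at most one. Let $\mathcal R_0\subset\mathcal R$ consist of those with the largest possible mass, $\min\{|m|,|f|\}$. The function
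\[
\Gamma(\rho):=\int_0^\rho\log\Big(\frac1r\log\frac1{1-r}\Big)\,dr
\]
is non-negative, convex and continuous on $[0,1]$. Define
\[
\W(\varrho):=\iint(\Phi+\tau-\tau\log\varrho)\,\varrho\,dm\,df-\tau\int\Gamma(\varrho_X)\,dm-\tau\int\Gamma(\varrho_Y)\,df.
\]

\begin{theorem}[Entropic transport as a large-market limit]\label{T:entropic}
Suppose $|\Phi(x,y)|\le a(x)+b(y)$ with $a$ and $b$ non-negative and integrable. Then $\W$ has a unique maximizer on each of $\mathcal R$ and $\mathcal R_0$. The measure $\frac1n\sum_{\M}\delta_{(x_i,y_j)}$ of the stable matching converges weakly, in probability, to $\varrho\,m\otimes f$, where:

\textup{(a)} in the centered regime \eqref{centered}, $\varrho$ maximizes $\W$ on $\mathcal R$, and $W_n/n\to\W(\varrho)$;

\textup{(b)} in the fixed regime \eqref{fixed}, $\varrho$ maximizes $\W$ on $\mathcal R_0$, and
\[
\big(W_n-\tau\min\{M_n,N_n\}\log n\big)/n\to\W(\varrho).
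\]
If $|m|=|f|$, the limit in \textup{(b)} is the entropic optimal transport plan, that is, the coupling of $m$ and $f$ that maximizes $\iint(\Phi-\tau\log\varrho)\varrho\,dm\,df$.
\end{theorem}

We now return to \eqref{model}. A man's type is $x=(k,\epsilon)$, with $k\in\{1,\dots,I\}$ and $\epsilon=(\epsilon_0,\dots,\epsilon_J)$. A woman's type is $y=(l,\eta)$, with $l\in\{1,\dots,J\}$ and $\eta=(\eta_0,\dots,\eta_I)$. The observed types have masses $m_k,f_l>0$. The tastes have arbitrary laws, which may depend on $k$ or $l$, and
\[
\Phi(x,y)=\Phi_{kl}+\epsilon_l-\epsilon_0+\eta_k-\eta_0.
\]
Let $\mu_{kl}$ be the limit of $1/n$ times the number of marriages between observed types $k$ and $l$. Put $\mu_{k0}=m_k-\sum_l\mu_{kl}$ and $\mu_{0l}=f_l-\sum_k\mu_{kl}$.

Consider an auxiliary discrete choice problem with parameters $\bar u=(\bar u_{kl})$. A man of observed type $k$ receives $\epsilon_0$ from option $0$ and $\bar u_{kl}+\epsilon_l+\tau\gamma_l$ from option $l\ge1$. The $\gamma_l$ are standard Gumbel variables, independent of each other and of $\epsilon$. Let $P^m_{kl}(\bar u)$ be the probability that he chooses $l$. Define $P^f_{kl}(\bar v)$ for women in the same way.

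\begin{theorem}[Solution of the non-separable model]\label{T:closed}
\textup{(a)} In the centered regime, the system
\begin{equation}\label{system}
\mu_{kl}=m_kP^m_{kl}(\bar u)=f_lP^f_{kl}(\bar v),\qquad
\bar u_{kl}+\bar v_{kl}=\Phi_{kl}+\tau\log\mu_{kl}
\end{equation}
has a unique real solution $(\mu,\bar u,\bar v)$, and its component $\mu$ is the limiting marital distribution.

\textup{(b)} In the fixed regime, suppose $|m|=|f|$ and the tastes are integrable. Then the limiting marital distribution satisfies \eqref{system} for some $\bar u,\bar v$, with option $0$ removed from both choice problems.
\end{theorem}

\begin{corollary}[Cobb-Douglas matching function]\label{C:CD}
In the centered regime, suppose each person's tastes are independent. Suppose that $\epsilon_0$ and the $\epsilon_l+\tau\gamma_l$ have the law of $\sigma_m\gamma_1$, and that $\eta_0$ and the $\eta_k+\tau\gamma_k$ have the law of $\sigma_f\gamma_1$. Then \eqref{CD} holds. Such tastes exist for all $\sigma_m,\sigma_f\ge\tau$.
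\end{corollary}

When $\xi$ is Gumbel, this hypothesis says that a person's total shock toward any given partner is Gumbel.

Our last result concerns the specification simulated in \cite{CNS}. There it is conjectured that wrongly assuming separability causes only a small bias in the estimated complementarity $D_2\Phi:=\Phi_{11}+\Phi_{22}-\Phi_{12}-\Phi_{21}$.

\begin{corollary}[Bias of the Choo-Siow estimator]\label{C:bias}
In the fixed regime, let $|m|=|f|$ and $I=J=2$, and let the tastes be i.i.d.\ Gumbel with scale $\sigma>0$. Then $D_2\Phi=\Sigma\,D_2\log\mu$ for a number $\Sigma$ satisfying
\[
\max\{\tau,2\sigma-\tau\}\le\Sigma\le2\sigma+\tau,\qquad
\Sigma=2\sigma-\tau+O(\tau^2)\quad\text{as }\tau\to0.
\]
\end{corollary}

The Choo-Siow estimate of $D_2\Phi$ converges to $2\sigma D_2\log\mu$, so its limit always has the correct sign. If $D_2\Phi\neq0$ and $\tau<2\sigma$, its relative bias is at most $\tau/(2\sigma-\tau)$, and equals $\tau/(2\sigma)+O(\tau^2)$.

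The bias is therefore of first order in $\tau$, even for the symmetric logistic law of $\xi$. The quadratic rate stated for symmetric shocks in \cite[\S3.2.1]{CNS} presumes smooth dependence on the signed scale of the shock. It does not hold when $n\to\infty$ is taken before $\tau\to0$.

\section{Derived statics and further conjectures}\label{S:derived}

The limit depends on the transfer technology only through $\lambda$. For an example, let $\F^0\subset\R^2$ be non-empty, closed, downward closed, and bounded above in each coordinate. Translate it by $(\xi_{ij}-\frac12\log n,\ \xi'_{ij}-\frac12\log n)$, where $\xi,\xi'$ are independent standard exponential variables, and let $\F_{ij}$ be the part that lies in the quadrant. For large $n$, a change of variables gives $\lambda_n=e^{\Phi-u-v}$ with
\[
\Phi=\log\int_{\F^0}e^{u+v}\,du\,dv.
\]
The same calculation applies when $\F^0$ depends on the types, provided it is locally uniformly bounded above and $\Phi$ is continuous. Every such technology produces the marital distribution of a market with perfect transfers. In particular, \eqref{CD} with $\sigma_m=\sigma_f=\tau$ is the Dagsvik-Menzel formula, now obtained with transferable utility.

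By \eqref{system}, a single table of marriages cannot reveal $\tau$. The same table arises from a separable model with perturbed tastes and surplus $\Phi_{kl}+\tau\log\mu_{kl}$. Markets of different sizes can reveal it, because multiplying all populations by $c$ affects marriage rates exactly as adding $\tau\log c$ to $\Phi$ does.

In \eqref{CD}, put $\Sigma=\sigma_m+\sigma_f-\tau$. The elasticities $\sigma_m/\Sigma$ and $\sigma_f/\Sigma$ sum to $1+\tau/\Sigma$, and they range over all pairs of numbers at most one whose sum exceeds one. The parameter $n$ cancels if \eqref{CD} is written using head counts $n\mu$ and the uncentered surplus $\Phi-\tau\log n$.

The convex function of \cite{DLMS} survives in this case. Put $z_k=(\sigma_m/\Sigma)\log\mu_{k0}$ and $z_{I+l}=(\sigma_f/\Sigma)\log\mu_{0l}$. The population vector is then the gradient of
\[
\frac{\sigma_m}{\Sigma}\sum_ke^{\Sigma z_k/\sigma_m}+\frac{\sigma_f}{\Sigma}\sum_le^{\Sigma z_{I+l}/\sigma_f}+\sum_{k,l}e^{\Phi_{kl}/\Sigma+z_k+z_{I+l}}.
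\]
Hence the derivative of $z$ with respect to the populations is symmetric and positive definite.

We obtain no rates of convergence. We conjecture that under the hypotheses of Corollary \ref{C:CD}, the marriage counts have Gaussian fluctuations of order $\sqrt n$. We also leave open the fixed regime with imperfect transfers.

\subsection{Summary of comparative statics}
\begin{itemize}
\item The directions of the substitution effects found in \cite{DLMS} persist, as weak inequalities, under (A1)--(A3).
\item Under \eqref{CD}, the symmetry of percentage responses found there persists after weighting by $\sigma_m$ and $\sigma_f$, but constant returns to scale fail.
\item Under \eqref{centered}, Theorem \ref{T:variational}(c) shows that a typical couple's range of stable divisions has an exponentially distributed length with mean $\tau$. In separable markets, by contrast, this range shrinks to a point \cite{KSS}.
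\end{itemize}

\section{Uniqueness and Comparative Statics (Proof of Theorem \ref{T:statics})}\label{S:unique}

\begin{claim}[Structure of an equilibrium]\label{C:structure}
In any equilibrium, $h^m(x,0)<\infty$ for almost every $x$. Moreover, almost everywhere,
\[
U(x,s)=\min\{u\ge0\mid h^m(x,u)\le s\},\qquad h^m(x,U(x,s))=\min\{s,h^m(x,0)\}.
\]
The two displayed formulas also hold for women.
\end{claim}

\begin{proof}
Applying (A3) with $u=U(x,s)$ gives $h^m(x,0)\le Cs+\|\kappa\|_{L^1}$. By (A2), $h^m(x,\cdot)$ is strictly decreasing where it is finite and positive. If $U(x,s)>0$, then $h^m(x,U(x,s))=s$, so $h^m(x,u)>s$ for all $u<U(x,s)$. If $U(x,s)=0$, then $h^m(x,0)\le s$. Both formulas follow, and their proof did not use (A3).
\end{proof}

We shall use the identity
\begin{equation}\label{minint}
\int_0^\infty\min\{s,s_0\}\,e^{-s}\,ds=1-e^{-s_0},\qquad s_0\in[0,\infty].
\end{equation}
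With the claim, it shows that the $X$-marginal of $\mu$ has density $1-e^{-h^m(x,0)}$. This is also the probability that $U(x,s)>0$. We have thus proved the formula for singles in Theorem \ref{T:main}, and the identity
\begin{equation}\label{mass}
|\mu|=\tilde m(U>0).
\end{equation}

To prove Theorem \ref{T:statics}, set
\[
\pi=\lambda(x,y,U,V),\quad\pi'=\lambda(x,y,U',V'),\quad
\mathsf A=\{U>U'\}\subset\tilde X,\quad\mathsf B=\{V<V'\}\subset\tilde Y.
\]
By \eqref{eq}, both $\pi$ and $\pi'$ are integrable with respect to $\tilde m'\otimes\tilde f$. On $\mathsf A$ we have $U>0$, and on $\mathsf B$ we have $V'>0$. Therefore
\[
\int\pi\,d\tilde f=s\ge\int\pi'\,d\tilde f\quad\text{on }\mathsf A,\qquad
\int\pi'\,d\tilde m'=t\ge\int\pi\,d\tilde m'\quad\text{on }\mathsf B.
\]
Integrate these inequalities and add them. The contributions of $\mathsf A\times\mathsf B$ cancel, leaving
\[
0\le\iint_{\mathsf A\times\mathsf B^c}(\pi-\pi')\,d\tilde m'\,d\tilde f+\iint_{\mathsf A^c\times\mathsf B}(\pi'-\pi)\,d\tilde m'\,d\tilde f.
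\]
By (A2), each integrand is negative except where $\pi=\pi'=0$. Hence $\pi=\pi'=0$ almost everywhere on both sets.

By Claim \ref{C:structure}, for almost every $x$ we have $U(x,s)=0$ for almost all large $s$. Such points $(x,s)$ lie in $\mathsf A^c$. Thus $\lambda(x,y,0,V(y,t))=0$ for almost every $x$ and almost every $(y,t)\in\mathsf B$. By monotonicity, $\pi'$ vanishes on $\tilde X\times\mathsf B$. Since $\int\pi'\,d\tilde m'=t>0$ on $\mathsf B$, the set $\mathsf B$ is null. Then $\pi$ vanishes on $\mathsf A\times\tilde Y$, so $\mathsf A$ is null too.

This proves Theorem \ref{T:statics}. Taking $(m',f')=(m,f)$ and exchanging the two equilibria proves the uniqueness in Theorem \ref{T:main}.

\section{The Large-Market Limit (Proof of Theorem \ref{T:main})}\label{S:cavity}

\subsection{Cavity values bound all stable outcomes}
For a set $S$ of people, write $S-i$ for the set with person $i$ deleted. Define \emph{cavity values} by induction on $|S|$:
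\begin{equation}\label{cavity}
\begin{aligned}
U_i(S)&=\max\big(\{0\}\cup\{u\mid(u,V_j(S-i))\in\F_{ij}\text{ for some woman }j\in S\}\big),\\
V_j(S)&=\max\big(\{0\}\cup\{v\mid(U_i(S-j),v)\in\F_{ij}\text{ for some man }i\in S\}\big).
\end{aligned}
\end{equation}

\begin{lemma}[Monotonicity]\label{L:mono}
Deleting a person weakly raises the cavity values of the others of the same sex, and weakly lowers those of the opposite sex.
\end{lemma}

\begin{proof}
Use induction on $|S|$, and consider $U_i(S)$. Deleting another man lowers each $V_j(S-i)$, by the inductive hypothesis. This enlarges the set in \eqref{cavity}. Deleting a woman removes her offers and raises the remaining $V_j(S-i)$, which shrinks that set. The argument for $V_j(S)$ is symmetric.
\end{proof}

Given the types, $V_j(S-i)$ is independent of $\F_{ij}$. Since $\lambda_n$ is continuous, the following holds almost surely, for all $S$, $i$, $j$ and all rational $q>0$:
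\begin{equation}\label{noties}
(q,V_j(S-i))\in\F_{ij}\ \Longrightarrow\ (q,V_j(S-i)+\delta)\in\F_{ij}\text{ for some }\delta>0.
\end{equation}
The same is true with the sexes exchanged.

\begin{lemma}[Bounds on stable payoffs]\label{L:bounds}
Almost surely, every stable outcome of every $S$ has the following properties, as well as their analogues for women:
\textup{(i)} $u_i\le U_i(S)$;
\textup{(ii)} if $i$ is married to $j$, then $u_i\ge U_i(S-j)$;
\textup{(iii)} if $i$ is single, then $U_i(S)=0$.
\end{lemma}

\begin{proof}
Use induction on $|S|$. Suppose $i$ is married to $j$. The outcome restricted to $S-j-i$ is stable, so $v_{j'}\le V_{j'}(S-j-i)$ for every woman $j'\ne j$. If $u_i<U_i(S-j)$, there are a rational $q>u_i$ and a woman $j'\neq j$ with $(q,V_{j'}(S-j-i))\in\F_{ij'}$. By \eqref{noties}, the pair $(i,j')$ violates stability. This proves (ii). The same argument, using the restriction to $S-i$, proves (iii).

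Statement (i) is trivial if $i$ is single. If he is married to $j$, the female version of (ii) gives $v_j\ge V_j(S-i)$. Hence $(u_i,V_j(S-i))\in\F_{ij}$, and so $u_i\le U_i(S)$.
\end{proof}

Abbreviate $U_i=U_i(G)$ and $V_j=V_j(G)$, and define the set of \emph{candidate pairs}
\[
\C:=\{(i,j)\mid(U_i(G-j),V_j(G-i))\in\F_{ij}\}.
\]
By Lemma \ref{L:bounds}, every stable matching satisfies $\M\subset\C$ and $|\M|\ge\#\{i\mid U_i>0\}$. A \emph{cutoff} will mean a compactly supported continuous function with values in $[0,1]$. For cutoffs $\chi$ on $X$ and $\zeta$ on $Y$, we obtain
\begin{equation}\label{count}
\#\{i\mid U_i>0\}\le\sum_{(i,j)\in\M}\chi(x_i)\zeta(y_j)+\sum_i(1-\chi(x_i))+\sum_j(1-\zeta(y_j)).
\end{equation}

\subsection{Insensitivity to a few individuals}
Put $\theta(u)=u/(1+u)$, with $\theta(\infty)=1$. Keeping the $n$th law of the sets $\F_{ij}$, define
\[
\Delta_n(M,N):=\E\theta(U_1)-\E\theta(V_1)\in[-1,1],
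\]
computed in a market with $M$ men and $N$ women. By Lemma \ref{L:mono}, $\Delta_n$ is non-increasing in $M$ and non-decreasing in $N$. Set
\[
d_n(M,N):=\Delta_n(M-2,N)-\Delta_n(M,N-2)\ge0.
\]
Let $T$ consist of at most two men and at most two women, with $i\notin T$. Both $U_i(G)$ and $U_i(G-T)$ lie between a value obtained by deleting two women and a value obtained by deleting two men. By exchangeability,
\begin{equation}\label{insens}
\E\big|\theta(U_i(G))-\theta(U_i(G-T))\big|\le d_n(M_n,N_n),
\end{equation}
and likewise for $V_j$.

Call a sequence of sizes with $M_n/n\to|m|$ and $N_n/n\to|f|$ \emph{regular} if $d_n(M_n,N_n)\to0$. For a regular sequence, (A1) and \eqref{insens} give the following \emph{replacement rule}. When $(x_i,y_j)$ is restricted to a compact set, the quantities
\[
\lambda_n\big(x_i,y_j,U_i(G-T),V_j(G-T')\big)
\]
are uniformly bounded for large $n$, and differ from $\lambda(x_i,y_j,U_i,V_j)$ by $o(1)$ in $L^1$. Here $T$ and $T'$ are sets as above. The rule also holds with a constant in place of either cavity value. We assume regularity until \S\ref{SS:end}.

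Define random measures on $X\times[0,\infty]$ and $Y\times[0,\infty]$ by
\[
\alpha_n=\frac1n\sum_i\delta_{(x_i,U_i)},\qquad\beta_n=\frac1n\sum_j\delta_{(y_j,V_j)}.
\]

\begin{lemma}[Counting candidates]\label{L:count}
For non-negative $g\in C_c(X\times Y)$, let
\[
Z_n=\frac1n\sum_{(i,j)\in\C}g(x_i,y_j),\qquad\bar Z_n=\iint g\lambda\,d\alpha_n\,d\beta_n.
\]
Then $\E Z_n=\E\bar Z_n+o(1)$ and $\E Z_n^2\le\E\bar Z_n^2+o(1)$.
\end{lemma}

\begin{proof}
Neither $U_i(G-j)$ nor $V_j(G-i)$ involves $\F_{ij}$. Given everything except $\F_{ij}$, the probability that $(i,j)\in\C$ is therefore $\lambda_n(x_i,y_j,U_i(G-j),V_j(G-i))/n$. The replacement rule gives the first assertion.

For the second, note that a pair with types in $\spt g$ has $\F_{ij}\neq\emptyset$ with probability $O(1/n)$, independently over pairs given the types. So the terms of $Z_n^2$ in which the two pairs share a person contribute $O(1/n)$ in expectation. For disjoint pairs $(i,j)$ and $(i',j')$ in $\C$, Lemma \ref{L:mono} gives
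\[
(U_i(G-j-j'),V_j(G-i-i'))\in\F_{ij},\qquad(U_{i'}(G-j-j'),V_{j'}(G-i-i'))\in\F_{i'j'}.
\]
These four cavity values involve neither $\F_{ij}$ nor $\F_{i'j'}$. The conditional probability of the two inclusions is thus a product of two factors $\lambda_n/n$. Apply the replacement rule to each factor and sum.
\end{proof}

\subsection{Every limit is an equilibrium}
The type marginals of $\alpha_n$ and $\beta_n$ converge to $m$ and $f$, and $[0,\infty]$ is compact. Hence the laws of $(\alpha_n,\beta_n)$ are tight. Let $(\alpha,\beta)$ be a subsequential limit in law, which a priori is random. Disintegrate $\alpha=m(dx)\,\alpha_x(du)$, and put
\[
h(x,u):=\int\lambda(x,y,u,v)\,d\beta(y,v)\in[0,\infty].
\]

\begin{lemma}[One-sided bound on offers]\label{L:offers}
Almost surely, for almost every $x$ and all finite $u\ge0$, we have $\alpha_x([0,u])\le e^{-h(x,u)}$.
\end{lemma}

\begin{proof}
Fix $u>0$, a non-negative $g\in C_c(X)$, and a cutoff $\zeta$ on $Y$. For a set $T$ of men, put
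\[
H^T(x)=\frac1n\sum_{y_j\in\spt\zeta}\lambda(x,y_j,u,V_j(G-T)).
\]
For $i\in T$, let $E_i^T$ be the event that $(u,V_j(G-T))\notin\F_{ij}$ for every $j$ with $y_j\in\spt\zeta$. Then $\{U_i<u\}\subset E_i^{\{i\}}$. Define
\[
R_i=g(x_i)\big(1_{E_i^{\{i\}}}-e^{-H^\emptyset(x_i)}\big),\qquad
R_i^T=g(x_i)\big(1_{E_i^T}-e^{-H^T(x_i)}\big).
\]

Take $T=\{i,i'\}$ with $i\ne i'$, and suppose $x_i\in\spt g$. The events $(u,v)\in\F_{ij}$ are nested in $v$. So, given the types and the market $G-i$, the probability that $E_i^{\{i\}}$ and $E_i^T$ differ is at most
\[
\frac1n\sum_{y_j\in\spt\zeta}\big|\lambda_n(x_i,y_j,u,V_j(G-i))-\lambda_n(x_i,y_j,u,V_j(G-T))\big|.
\]
The replacement rule now shows that $R_i-R_i^T\to0$ in $L^1$.

Given the types and the market $G-T$, the variables $R_i^T$ and $R_{i'}^T$ are independent. Their conditional means are uniformly $o(1)$, because $\prod_j(1-\lambda_n/n)=e^{-H^T}+o(1)$ when the types lie in compact sets. All these variables are bounded, so $\E R_iR_{i'}\to0$. Hence $\frac1n\sum_iR_i\to0$ in $L^2$.

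Since $H^\emptyset\ge\int\zeta\lambda\,d\beta_n$, it follows that
\[
\int g(x)1_{\{u'<u\}}\,d\alpha_n(x,u')\le\int g(x)\exp\Big(-\int\zeta(y)\lambda(x,y,u,v)\,d\beta_n\Big)\,d\alpha_n+o_P(1),
\]
where $o_P(1)$ tends to zero in probability. The left side is lower semicontinuous in $\alpha_n$, and the integral on the right is continuous in $(\alpha_n,\beta_n)$. The inequality therefore holds almost surely for $(\alpha,\beta)$, with no error term.

Use a countable dense family of functions $g$, all rational $u$, and cutoffs $\zeta\uparrow1$. This gives $\alpha_x([0,u))\le e^{-h(x,u)}$ for almost every $x$ and all rational $u>0$. The function $h(x,\cdot)$ is right-continuous by monotone convergence, and the lemma follows.
\end{proof}

\begin{claim}[Identification of the limit]\label{C:limit}
An equilibrium $(U,V)$ exists, and $\alpha_n,\beta_n$ converge in probability to the images of $\tilde m,\tilde f$ under $(x,U)$ and $(y,V)$.
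\end{claim}

\begin{proof}
Represent $\alpha_x$ by its quantile function
\[
U(x,s):=\min\{u\in[0,\infty]\mid\alpha_x([0,u])\ge e^{-s}\},
\]
and represent $\beta$ by $V$ in the same way. Then $h=h^m$. Put $s_0(x)=-\log\alpha_x(\{0\})$, so that $U(x,s)>0$ exactly when $s<s_0(x)$. Lemma \ref{L:offers}, together with $h(x,\infty)=0$, gives $h(x,U(x,s))\le s$ and $h(x,0)\le s_0(x)$. Hence
\begin{equation}\label{onesided}
h(x,U(x,s))\le\min\{s,s_0(x)\}.
\end{equation}
Integrating with the help of \eqref{minint}, we find that almost surely
\begin{equation}\label{upper}
\iint\lambda\,d\alpha\,d\beta\le\alpha(u>0).
\end{equation}

The count \eqref{count} supplies the reverse inequality. Use $\M\subset\C$ there, divide by $n$, take expectations, and apply Lemma \ref{L:count}. Since $\{u>0\}$ is open, we obtain
\[
\E\,\alpha(u>0)\le\E\iint\chi\zeta\lambda\,d\alpha\,d\beta+\int(1-\chi)\,dm+\int(1-\zeta)\,df.
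\]
Letting $\chi,\zeta\uparrow1$ shows that \eqref{upper} is almost surely an equality. So \eqref{onesided} is an equality almost everywhere. This is the first line of \eqref{eq}. It also forces $U<\infty$, since $h(x,\infty)=0$.

The second line of \eqref{eq} follows by exchanging the sexes, since only (A1) has been used. Thus $(U,V)$ is almost surely an equilibrium. By uniqueness, all subsequential limits equal the same deterministic pair.
\end{proof}

\subsection{Removing regularity and counting marriages}\label{SS:end}
Let $(M_n,N_n)$ now be any sequence of sizes as in \S\ref{S:model}. The sum of $d_n(M_n+2r,N_n-2r)$ over an interval of integers $r$ telescopes, and so is at most $2$. We can therefore choose
\[
-\sqrt n\le r_n^-\le-1,\qquad1\le r_n^+\le\sqrt n
\]
so that both sequences $(M_n+2r_n^\pm,N_n-2r_n^\pm)$ are regular. In particular, regular sequences exist.

By Claim \ref{C:limit}, $\Delta_n$ has the same limit along these two sequences. By monotonicity,
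\[
d_n(M_n,N_n)\le\Delta_n(M_n+2r_n^-,N_n-2r_n^-)-\Delta_n(M_n+2r_n^+,N_n-2r_n^+)\to0.
\]
Thus \emph{every} sequence is regular.

Claim \ref{C:limit} and Lemma \ref{L:count} now give $Z_n\to\int g\,d\mu$ in $L^2$. Claim \ref{C:limit} and \eqref{mass} give $\frac1n\#\{i\mid U_i>0\}\ge|\mu|-o_P(1)$. Fix cutoffs, and put $\delta=\int(1-\chi)\,dm+\int(1-\zeta)\,df$. By \eqref{count}, uniformly over stable $\M$,
\[
|\mu|-\delta-o_P(1)\le\frac1n\sum_{\M}\chi\zeta\le\frac1n\sum_{\C}\chi\zeta\le|\mu|+o_P(1).
\]
Since each person has at most one spouse, we conclude that
\begin{equation}\label{close}
\frac1n\sum_{\C\setminus\M}\chi\zeta\le\delta+o_P(1),\qquad
\frac1n\sum_{\M}(1-\chi\zeta)\le\delta+o_P(1).
\end{equation}
For bounded continuous $g$, the sum $\frac1n\sum_\M g$ is therefore within $2\delta\|g\|_\infty+o_P(1)$ of $\frac1n\sum_\C g\chi\zeta$. The latter converges to $\int g\chi\zeta\,d\mu$. For two stable matchings, \eqref{close} also gives
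\[
|\M\setminus\M'|\le\sum_\M(1-\chi\zeta)+\sum_{\C\setminus\M'}\chi\zeta\le n(2\delta+o_P(1)).
\]
Letting $\chi,\zeta\uparrow1$ completes the proof of Theorem \ref{T:main}.

\section{A Variational Principle (Proof of Theorem \ref{T:variational})}\label{S:variational}

\subsection{Payoffs (b), (c)}
Let $W(S)$ be the maximal total surplus of $S$. Considering the possible spouses of $i$ gives
\[
W(S)=\max\big\{W(S-i),\ \max_j\,[w_{ij}+W(S-i-j)]\big\}.
\]
So the marginal contributions $W(S)-W(S-i)$ satisfy \eqref{cavity}, and they are the cavity values. A person's marginal contribution is his or her highest stable payoff \cite{Leonard}. Thus Claim \ref{C:limit} proves (b).

For a couple $(i,j)$ we have $W(G)=w_{ij}+W(G-i-j)$. The husband's stable payoffs therefore range from $w_{ij}-V_j=U_i(G-j)$ to $U_i=w_{ij}-V_j(G-i)$.

Let $\omega:[0,\infty]\to[0,\infty]$ be continuous and non-decreasing, with $\omega(r)\ge r$. The pairs satisfying $w_{ij}\ge\omega(U_i(G-j)+V_j(G-i))$ form a subset of $\C$. The proof of Lemma \ref{L:count} applies to this subset, with the rate $\Lambda(x,y,\omega(u+v))$. Together with \eqref{close}, it gives
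\begin{equation}\label{marks}
\frac1n\#\{(i,j)\in\M\mid w_{ij}\ge\omega(U_i(G-j)+V_j(G-i))\}\to\iint\Lambda(x,y,\omega(U+V))\,d\tilde m\,d\tilde f
\end{equation}
in probability. Taking $\omega(r)=r+z$ proves (c).

\subsection{Total surplus and convexity (a)}
Take $\omega(r)=\max\{r,z\}$. Since $\M\subset\C$, the left side of \eqref{marks} counts the couples with $w_{ij}\ge z$. These normalized counts are bounded, so we may integrate over any bounded range of $z$. The remaining surplus is controlled by
\[
\sum_{\M}(w_{ij}-3z)_+\le\sum_i(a(x_i)-z)_++\sum_j(b(y_j)-z)_++\sum_{i,j}(w_{ij}-a(x_i)-b(y_j)-z)_+.
\]
By \eqref{UI}, the upper limit of $1/n$ times the expectation of the right side tends to zero as $z\to\infty$. Hence $W_n/n$ converges to the finite quantity
\[
\int_0^\infty\!\!\iint\Lambda(\max\{z,U+V\})\,d\tilde m\,d\tilde f\,dz
=\iint\big[(U+V)\Lambda(U+V)+\bar\Lambda(U+V)\big]\,d\tilde m\,d\tilde f,
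\]
where we suppress the arguments $x,y$. By \eqref{eq}, this quantity equals $\mathcal E(U,V)$.

Now let $U',V'\ge0$ satisfy $\mathcal E(U',V')<\infty$, and write $r=U+V$ and $r'=U'+V'$. Using \eqref{eq} again,
\begin{align*}
\mathcal E(U',V')-\mathcal E(U,V)={}&\int(s-h^m(x,U))\,U'\,d\tilde m+\int(t-h^f(y,V))\,V'\,d\tilde f\\
&+\iint\big[\bar\Lambda(r')-\bar\Lambda(r)+\Lambda(r)(r'-r)\big]\,d\tilde m\,d\tilde f.
\end{align*}
All three integrands are non-negative, the last because $\bar\Lambda$ is convex with derivative $-\Lambda$. If they all vanish, then $\Lambda(r')=\Lambda(r)$ almost everywhere and $(U',V')$ satisfies \eqref{eq}. Uniqueness of the equilibrium completes the proof.

\section{Exponential Tails (Proof of Theorems \ref{T:entropic}, \ref{T:closed} and the Corollaries)}\label{S:exponential}

In proving the two theorems, we divide all utilities by $\tau$ and so assume $\tau=1$. For the rate \eqref{exprate}, put
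\[
p(x)=\int_0^\infty e^{-U(x,s)-s}\,ds,\qquad q(y)=\int_0^\infty e^{-V(y,t)-t}\,dt.
\]
Then $h^m(x,u)=A(x)e^{-u}$ and $h^f(y,v)=B(y)e^{-v}$, where
\begin{equation}\label{AB}
A=\int e^{\Phi}q\,df,\qquad B=\int e^{\Phi}p\,dm.
\end{equation}
The conditions \eqref{eq} say that $A$ and $B$ are finite almost everywhere, that $U=(\log(A/s))_+$, and that $V=(\log(B/t))_+$. By \eqref{minint},
\begin{equation}\label{pq}
p=\frac{1-e^{-A}}A,\qquad q=\frac{1-e^{-B}}B.
\end{equation}
Conversely, every positive finite solution of \eqref{AB}--\eqref{pq} defines an equilibrium. Its marital distribution has density $\varrho=e^\Phi pq$.

\subsection{Entropic transport (Theorem \ref{T:entropic})}
\emph{Step 1: concavity.} The function $\W$ is bounded above on $\mathcal R$ and finite at the constant density in $\mathcal R_0$. It is upper semicontinuous in $L^1$. For the entropy term this is Fatou's lemma. For the term $\iint\Phi\varrho$ it follows by truncating $\Phi$, as in Step 4 below. Since $(r\log r)''=1/r$, the Cauchy-Schwarz inequality gives
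\[
\W\Big(\frac{\varrho+\varrho'}2\Big)\ge\frac{\W(\varrho)+\W(\varrho')}2+\frac{\|\varrho-\varrho'\|_{L^1}^2}{16|m|}.
\]
So maximizing sequences are Cauchy. On each of the closed convex sets $\mathcal R$ and $\mathcal R_0$ there is therefore a unique maximizer $\varrho^*$, and on that set
\begin{equation}\label{strong}
\W(\varrho)\le\W(\varrho^*)-\frac{\|\varrho-\varrho^*\|_{L^1}^2}{8|m|}.
\end{equation}

\emph{Step 2: the centered value for bounded $\Phi$.} In this case $A$ and $B$ lie between positive constants. The equilibrium density has $\varrho_X=1-e^{-A}$, so $\Gamma'(\varrho_X)=-\log p$. Similarly $\Gamma'(\varrho_Y)=-\log q$. Therefore
\[
\Phi-\log\varrho-\Gamma'(\varrho_X)-\Gamma'(\varrho_Y)=0,
\]
with all terms bounded. By concavity, $\varrho$ maximizes $\W$ on $\mathcal R$.

For $\rho=1-e^{-A}$ we have
\[
\int_0^As\log(A/s)\,e^{-s}\,ds=\rho\Gamma'(\rho)-\Gamma(\rho),
\]
because both sides vanish as $A\to0$ and have derivative $\rho/A-e^{-A}$ in $A$. Since $\bar\Lambda=\Lambda$ here, this identity gives $\mathcal E(U,V)=\W(\varrho)$. Condition \eqref{UI} follows from the tail of $\xi$. So Theorem \ref{T:variational} yields $W_n/n\to\max_{\mathcal R}\W$.

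\emph{Step 3: the fixed value for bounded $\Phi$.} Put $K_n=\min\{M_n,N_n\}$ and
\[
\mathcal V_n(c)=\max_\M\sum_\M\big(\Phi(x_i,y_j)+\xi_{ij}-\log n+c\big)-cK_n,
\]
where the maximum is over all matchings. We need the limit of $\mathcal V_n(\log n)/n$. For fixed $c$, Step 2 applied to $\Phi+c$ gives
\[
\frac{\mathcal V_n(c)}n\to\mathcal V(c):=\max_{\varrho\in\mathcal R}\big[\W(\varrho)-c\,\delta(\varrho)\big],\qquad
\delta(\varrho):=\min\{|m|,|f|\}-\|\varrho\|_{L^1}\ge0.
\]
The function $\mathcal V_n$ is convex and piecewise linear. Its slope is $-(K_n-|\M_c|)\le0$, where $\M_c$ is an optimal matching.

No single man and single woman of $\M_c$ have a positive surplus together. For $0\le c\le\log n$, each pair has a positive surplus whenever $\xi_{ij}>\log n-c+\|\Phi\|_\infty$. These events are independent, with probability at least $c_1e^c/n$, where $c_1>0$ does not depend on $c$ or $n$. Take $r=\lceil ne^{-c/2}\rceil\ge\sqrt n$. A union bound gives, for suitable constants $C$ and $c_0$,
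\[
\Pr(K_n-|\M_c|\ge r)\le\binom{M_n}r\binom{N_n}re^{-c_1e^cr^2/n}\le\big(Ce^{c}\exp(-c_1e^{c/2})\big)^r\le2^{-\sqrt n}
\]
whenever $c_0\le c\le\log n$. Integrating the slope, we get
\[
\E\,|\mathcal V_n(c)-\mathcal V_n(\log n)|\le2ne^{-c/2}+o(1)\qquad(c\ge c_0).
\]
Hence $\mathcal V_n(\log n)/n\to\mathcal V(\infty):=\lim_{c\to\infty}\mathcal V(c)$ in probability.

It remains to identify $\mathcal V(\infty)$. Clearly $\mathcal V$ is non-increasing and $\mathcal V(c)\ge\max_{\mathcal R_0}\W$. Let $\varrho^c$ attain $\mathcal V(c)$. For $c'>c$, inequality \eqref{strong} applied to $\Phi+c$ gives
\[
\|\varrho^c-\varrho^{c'}\|^2_{L^1}\le8|m|\big(\mathcal V(c)-\mathcal V(c')\big).
\]
So $\varrho^c$ converges as $c\to\infty$. Its limit $\varrho^\infty$ lies in $\mathcal R_0$, because $c\,\delta(\varrho^c)$ is bounded. Upper semicontinuity gives $\W(\varrho^\infty)\ge\mathcal V(\infty)$. Thus $\mathcal V(\infty)=\max_{\mathcal R_0}\W$.

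\emph{Step 4: unbounded $\Phi$.} Truncating $\Phi$ at $\pm2z$ changes it by at most $(a-z)_++(b-z)_+$. It therefore changes $\W$ by at most
\[
\int(a-z)_+\,dm+\int(b-z)_+\,df,
\]
and it changes $W_n/n$ by at most the same amount plus $o_P(1)$. Letting $z\to\infty$ extends both limits of values to all admissible $\Phi$.

\emph{Step 5: the matching.} In either regime, replace $\Phi$ by $\Phi+rg$, with $g$ bounded and continuous and $r\in\R$. The new maximal surplus is at least $W_n+r\sum_\M g$. By \eqref{strong}, the new maximum of $\W$ is at most $\W(\varrho^*)+r\iint g\varrho^*+2|m|\,\|g\|_\infty^2r^2$. Convergence of the values then gives
\[
r\Big(\frac1n\sum_\M g-\iint g\varrho^*\,dm\,df\Big)\le2|m|\,\|g\|_\infty^2r^2+o_P(1).
\]
Letting $r\to0$ from both sides proves the convergence of the matching. Finally, if $|m|=|f|$ then $\varrho_X=\varrho_Y=1$ on $\mathcal R_0$, so the $\Gamma$ terms are constant there. This proves Theorem \ref{T:entropic}.

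\subsection{The closed form (Theorem \ref{T:closed})}
Integrating over the men of observed type $k$ and the women of observed type $l$, respectively, define
\begin{equation}\label{PQ}
p_{kl}=\int_k e^{\epsilon_l-\epsilon_0}\,p\,dm,\qquad q_{kl}=\int_l e^{\eta_k-\eta_0}\,q\,df.
\end{equation}
Then define $\bar u$ and $\bar v$ by
\begin{equation}\label{ubar}
e^{\bar u_{kl}}=e^{\Phi_{kl}}q_{kl},\qquad e^{\bar v_{kl}}=e^{\Phi_{kl}}p_{kl}.
\end{equation}
Equations \eqref{AB} become
\begin{equation}\label{Asum}
A(x)=\sum_le^{\bar u_{kl}+\epsilon_l-\epsilon_0},\qquad B(y)=\sum_ke^{\bar v_{kl}+\eta_k-\eta_0}.
\end{equation}
In particular $\bar u$ and $\bar v$ are finite. Integrating $\varrho=e^\Phi pq$ gives $\mu_{kl}=e^{\Phi_{kl}}p_{kl}q_{kl}$, which is the last equation of \eqref{system}.

By Lemma \ref{L:gumbel}(i), a man with tastes $\epsilon$ chooses $l$ in the auxiliary problem with probability $e^{\bar u_{kl}+\epsilon_l-\epsilon_0}(1-e^{-A})/A$. By \eqref{pq}, it follows that $m_kP^m_{kl}(\bar u)=e^{\bar u_{kl}}p_{kl}=\mu_{kl}$. The same holds for women.

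Conversely, given a solution of \eqref{system}, define $A,B$ by \eqref{Asum}, then $p,q$ by \eqref{pq}, and $p_{kl},q_{kl}$ by \eqref{PQ}. The system says that
\[
\mu_{kl}=e^{\bar u_{kl}}p_{kl}=e^{\bar v_{kl}}q_{kl}=e^{\bar u_{kl}+\bar v_{kl}-\Phi_{kl}}.
\]
This implies \eqref{ubar}, and hence \eqref{AB}. So $p$ and $q$ come from the unique equilibrium, and \eqref{ubar} determines $\bar u$ and $\bar v$. This proves (a).

For (b) we use a standard fact \cite{Csiszar}, \cite[Theorem 4.2]{Nutz}. For a non-negative cost $c\in L^1(m\otimes f)$, the entropic optimal plan has density $e^{-c}p(x)q(y)$, with measurable $p,q$ taking values in $(0,\infty)$. Apply this to $c=a+b-\Phi$, and absorb $a$ and $b$ into $p$ and $q$. By Theorem \ref{T:entropic}(b), the limit again has density $e^\Phi pq$. The marginal conditions now give $p=1/A$ and $q=1/B$ in place of \eqref{pq}. Without option $0$, the choice probability in Lemma \ref{L:gumbel}(i) is $e^{\bar u_{kl}+\epsilon_l-\epsilon_0}/A$. So the calculation above applies unchanged.

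\subsection{Logit tastes (Corollaries \ref{C:CD} and \ref{C:bias})}
In Corollary \ref{C:CD}, both auxiliary choice problems are multinomial logits. Hence
\[
\bar u_{kl}=\sigma_m\log(\mu_{kl}/\mu_{k0}),\qquad\bar v_{kl}=\sigma_f\log(\mu_{kl}/\mu_{0l}).
\]
Substitution in \eqref{system} gives \eqref{CD}. The required tastes exist by Lemma \ref{L:gumbel}(ii).

For Corollary \ref{C:bias}, let $Z,Z'$ be independent standard logistic variables. Their distribution function $F_0$ satisfies $F_0'=F_0(1-F_0)$. Let $F$ be the distribution function of $\sigma Z+\tau Z'$, and let $\psi$ be the inverse function of $\log(F/(1-F))$. A difference of two independent standard Gumbel variables is logistic, so Theorem \ref{T:closed}(b) gives
\[
\bar u_{k1}-\bar u_{k2}=\psi\big(\log(\mu_{k1}/\mu_{k2})\big),\qquad
\bar v_{1l}-\bar v_{2l}=\psi\big(\log(\mu_{1l}/\mu_{2l})\big).
\]
Take double differences in \eqref{system} and apply the mean value theorem. This gives $D_2\Phi=\Sigma D_2\log\mu$ with
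\[
\Sigma=\psi'(r_1)+\psi'(r_2)-\tau,
\]
where $r_1$ lies between the two male log-odds above and $r_2$ between the two female ones.

To estimate $\psi'(r)$, put $z=\psi(r)$ and $\varphi(z')=F_0((z-\tau z')/\sigma)$. Then $F(z)=\E\varphi(Z')$ and $\sigma F'(z)=\E[\varphi(1-\varphi)(Z')]$. Therefore
\begin{equation}\label{psi}
\psi'(r)=\frac{F(z)(1-F(z))}{F'(z)}=\sigma+\frac{\Var\varphi(Z')}{F'(z)}.
\end{equation}
So $\psi'\ge\sigma$, and by symmetry $\psi'\ge\tau$. Next, $\varphi(Z')=\int1_{\{Z'\le z'\}}|\varphi'(z')|\,dz'$ and $\int|\varphi'|=1$. Jensen's inequality thus gives
\[
\Var\varphi(Z')\le\int F_0(1-F_0)\,|\varphi'|\,dz'=\E|\varphi'(Z')|=\tau F'(z).
\]
Hence $\max\{\sigma,\tau\}\le\psi'\le\sigma+\tau$, which proves the bounds on $\Sigma$.

These bounds imply $|D_2\log\mu|\le|D_2\Phi|/\sigma$. Since the margins are fixed and positive, the four numbers $\mu_{kl}$ stay away from zero as $\tau\to0$. So $r_1$ and $r_2$ stay bounded, and at the corresponding points $F'\ge F(1-F)/(\sigma+\tau)$ stays away from zero. Finally, $\Var\varphi(Z')=O(\tau^2)$, because $\varphi$ has Lipschitz constant $\tau/(4\sigma)$. Now \eqref{psi} gives $\Sigma=2\sigma-\tau+O(\tau^2)$.

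\appendix
\section{Two facts about Gumbel variables}

A standard Gumbel variable $\gamma$ has distribution function $\exp(-e^{-z})$.

\begin{lemma}\label{L:gumbel}
\textup{(i)} Let $\gamma_1,\dots,\gamma_J$ be independent standard Gumbel variables, let $c_l\in\R$, and put $A=\sum_le^{c_l}$. The largest of the $c_l+\gamma_l$ has index $l$ with probability $e^{c_l}/A$. Independently of this index, it is positive with probability $1-e^{-A}$.

\textup{(ii)} If $\sigma\ge\tau>0$, there is a random variable $\epsilon$, independent of $\gamma$, such that $\epsilon+\tau\gamma$ has the law of $\sigma\gamma$.
\end{lemma}

\begin{proof}
(i) The variables $e^{-c_l-\gamma_l}$ are independent and exponential, with rates $e^{c_l}$. Their minimum is exponential with rate $A$. It is independent of the minimizing index, which equals $l$ with probability $e^{c_l}/A$.

(ii) Let $\Xi$ be a positive stable variable with $\E e^{-r\Xi}=\exp(-r^{\tau/\sigma})$; when $\sigma=\tau$, this means $\Xi=1$. Put $\epsilon=\tau\log\Xi$. Then
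\[
\Pr(\epsilon+\tau\gamma\le z)=\E\exp(-\Xi e^{-z/\tau})=\exp(-e^{-z/\sigma}).\qedhere
\]
\end{proof}

\end{document}
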